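# Geometric Langlands Duality without Singular Support Conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geometric Langlands functor identifies coherent D-modules on $\mathrm{Bun}_{G^\vee}$ that are extended by zero from a quasi-compact open substack with arbitrary coherent complexes on $\mathrm{Flat}_G$. This extends the geometric Langlands equivalence from sheaves with nilpotent singular support to the whole category $\mathrm{IndCoh}(\mathrm{Flat}_G)$. In the language of Elliott and Yoo, it is S-duality for boundary conditions over the entire moduli space of vacua $\mathfrak h^*/W$. We then compute the semisimple part of the singular support from the equivariant stalks of a D-module, and prove that the categories for the groups $\mathrm{GL}_n$ assemble into a factorization category on the affine line.

## 1 Introduction

### 1.1 Goals

In this paper we'll remove the singular support condition from the geometric Langlands equivalence. Let $C$ be a smooth projective connected curve over $\mathbb C$, and let $G$ be a connected reductive group with Langlands dual $G^\vee$. The conjecture of Arinkin and Gaitsgory [AG], now a theorem [GLC1–5], is an equivalence
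$$\mathbb L\colon \mathrm D(\mathrm{Bun}_{G^\vee})\simeq \mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat}_G).$$
Here $\mathrm{Flat}_G$ is the derived stack of flat $G$-bundles on $C$, and the subscript imposes nilpotent singular support.

Elliott and Yoo [EY] interpreted this subscript in Kapustin–Witten gauge theory. The full category of boundary conditions in the B-twist is $\mathrm{IndCoh}(\mathrm{Flat}_G)$. Local observables spread it over a moduli space of vacua $\mathfrak h^*/W$, and the Arinkin–Gaitsgory category is the part lying over $0$.

Since S-duality should hold in every vacuum, the whole category ought to have an automorphic partner, whose restriction to $0$ is $\mathrm D(\mathrm{Bun}_{G^\vee})$. At the end of [EY, §3.4] they leave open what this partner is and how to compute supports in it. In [EY, §4.2] they predict that the categories for the groups $\mathrm{GL}_n$ factorize over the vacua. Our goals are to identify the partner, to prove the duality, and to use it to construct the factorization structure.

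### 1.2 Renormalization in Geometric Langlands

On a stack, a coherent D-module need not be a compact object. The constant sheaf on $B\mathbb G_m$ is an example. One *renormalizes* the category by declaring coherent objects to be compact. In the local theory this enlargement matches the passage from nilpotent to arbitrary singular support, by derived geometric Satake [BF], [AG, §12].

A global version has been expected for some time; besides [EY], see [BZN, Remark 3.16] and the appendices to [BZSV]. To our knowledge it has been available only for tori, from the work of Laumon and Rothstein [La, Ro], and for $C=\mathbb P^1$, from the work of V. Lafforgue [Laf].

For general $G$ and $C$, consider the *coarse* Langlands functor $\mathbb L_{\rm coarse}$, the composite of $\mathbb L$ with the projection to $\mathrm{QC}(\mathrm{Flat}_G)$. By [GLC1–5] it identifies compact D-modules with coherent complexes of nilpotent singular support. One can't extend this simply by comparing t-structures. If $G$ is non-abelian then $\mathbb L$ has unbounded amplitude, and $\mathbb L_{\rm coarse}$ kills the constant sheaf, which is a coherent D-module [GLC1, §2.1.4]. So we need a condition at infinity in $\mathrm{Bun}_{G^\vee}$, and we need a way to recognize coherence without a t-structure.

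### 1.3 Constructions and Results

Let $\mathrm D^{\rm coh}_!(\mathrm{Bun}_{G^\vee})$ be the category of D-modules $j_!F$, where $j$ is the inclusion of a quasi-compact open substack for which $j_!$ is defined, and $F$ is a bounded coherent complex on it. Let $\mathrm D^{\rm ren}(\mathrm{Bun}_{G^\vee})$ be the limit of the renormalized categories of all quasi-compact open substacks. Our main theorem is as follows.

**Theorem A** (Theorem 3.6). *For every $G$ and $C$, the coarse Langlands functor restricts to an equivalence*
$$\mathrm D^{\rm coh}_!(\mathrm{Bun}_{G^\vee})\simeq \mathrm{Coh}(\mathrm{Flat}_G).$$
*The functor $\mathbb L$ extends uniquely to an equivalence*
$$\mathbb L^{\rm ren}\colon \mathrm D^{\rm ren}(\mathrm{Bun}_{G^\vee})\simeq\mathrm{IndCoh}(\mathrm{Flat}_G),$$
*which is compatible with derived Hecke operators, the spectral action and Eisenstein series. It respects the action of local observables, and its restriction to the vacuum $0$ is $\mathbb L$.*

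The first statement is the "best hope" of Beilinson and Drinfeld for bounded coherent categories. It mentions neither ind-coherent sheaves nor singular support.

We take the equivalence $\mathbb L$ as an input. The new step is to show that *the category at the vacuum $0$ determines the category over all vacua*. We define a class of *Koszul-finite* objects in any compactly generated dg category, using no additional structure. We then show that on both sides of $\mathbb L$ these are exactly the coherent objects appearing in Theorem A.

We draw two consequences.

**Theorem B** (Theorem 4.1). *Let $F\in \mathrm D^{\rm coh}_!(\mathrm{Bun}_{G^\vee})$. A homogeneous invariant polynomial of positive degree vanishes on the singular support of $\mathbb L^{\rm ren}F$ if and only if the corresponding characteristic class acts locally nilpotently on every torus-equivariant $!$-stalk of $F$.*

Let $t$ be a parameter of degree $2$, as in [EY].

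**Theorem C** (Theorem 4.3). *The categories $\mathrm{IndCoh}(\mathrm{Flat}_{\mathrm{GL}_n})[t^{\pm1}]$ determine a factorization category on $\mathbb A^1$, whose fiber at a set of $k$ distinct points is*
$$\bigoplus_{n_1,\dots,n_k\ge1}\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat}_{\mathrm{GL}_{n_1}\times\cdots\times \mathrm{GL}_{n_k}})[t^{\pm1}].$$

This is the categorical form of the factorization conjecture of [EY]. It yields a factorization algebra of Hochschild chains. We don't obtain the version with Hochschild cochains displayed in [EY], and Remark 4.6 explains the obstruction.

### 1.4 Summary of the Paper

Section 2 contains the reconstruction theorem, which is a statement about abstract dg categories. In Section 3 we find the Koszul-finite D-modules on $\mathrm{Bun}_{G^\vee}$ and prove Theorem A. Section 4 contains Theorems B and C. The latter needs a localization theorem whose proof we postpone to Appendix A.

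We work over $\mathbb C$. Our dg categories are cocomplete, and functors between them are continuous, apart from the evident small categories of coherent or compact objects.

## 2 Boundary Conditions at a Single Vacuum

In this section we'll explain how to recover a category from its restriction to the zero locus of some local observables. The essential hypothesis is that the observables have positive degree.

### 2.1 Support Conditions

Let $\mathcal B$ be a compactly generated dg category. An *operator* of degree $n$ is a class $a\in \mathrm{HH}^n(\mathcal B)$ with $n$ even, that is, a natural transformation $\mathrm{id}\to\mathrm{id}[n]$. We write
$$F/a=\mathrm{cone}(F\to F[n]),\qquad F[a^{-1}]=\mathrm{colim}(F\to F[n]\to F[2n]\to\cdots).$$
For a finite sequence $\mathbf a=(a_1,\dots,a_r)$ we define $F/\mathbf a$ by iteration. We call $F$ *$\mathbf a$-torsion* if $F[a_i^{-1}]=0$ for all $i$. The following facts are standard [BIK], [AG, §3].

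- An object $F$ is torsion if and only if each $a_i$ is locally nilpotent on $\mathrm{Ext}^\bullet(Q,F)$ for every compact $Q$. If $F$ is compact, this means that each $a_i$ is nilpotent on $F$.
- The subcategory $\mathcal B_{\mathbf a}$ of torsion objects is generated by the objects $Q/\mathbf a$ with $Q$ compact. Its inclusion has a continuous right adjoint $\Gamma$, the composite of the functors $F\mapsto\mathrm{fib}(F\to F[a_i^{-1}])$. So the inclusion preserves compact objects. Both $\mathcal B_{\mathbf a}$ and $\Gamma$ are compatible with tensor products and base change.
- If the $a_i$ belong to a commutative ring of operators, then $\mathcal B_{\mathbf a}$ depends only on their zero locus $Z$. It is the *restriction* $\mathcal B_Z$ of [EY], and we say its objects are *supported on* $Z$. For disjoint closed sets, $\mathcal B_{Z\sqcup Z'}=\mathcal B_Z\oplus\mathcal B_{Z'}$.

Positivity enters through the following observation.

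**Lemma 2.1.** *Suppose $\mathcal B$ has a t-structure compatible with filtered colimits, and $a$ has degree $n>0$. Then $a$ acts by zero on cohomology objects. Hence $F[a^{-1}]$ has no cohomology, and there are exact sequences*
$$0\to H^{i+n}(F)\to H^i(F/a)\to H^{i+1}(F)\to0.\tag{2.1}$$

*Proof.* The map $\tau^{\le i}F\to F$ is an isomorphism on $H^i$. By naturality, $a\colon H^i(F)\to H^{i+n}(F)$ factors through $H^{i+n}(\tau^{\le i}F)=0$. ∎

### 2.2 Koszul-Finite Objects

**Definition 2.2.** An object $F$ of a compactly generated dg category $\mathcal C$ is *Koszul-finite* if there is a finite sequence $\mathbf b$ of operators of positive degree on $\mathcal C$ such that every object of $\mathcal C$ is $\mathbf b$-torsion and $F/\mathbf b$ is compact.

The sequence $\mathbf b$ is not fixed in advance, so every equivalence of dg categories preserves Koszul-finiteness. Note also that a $b$-torsion object $N$ with $N/b=0$ vanishes, since then $N=N[b^{-1}]$.

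**Theorem 2.3.** *Let $\mathcal K$ be a small idempotent complete stable dg category with a bounded t-structure whose heart is noetherian. Let $\mathbf a$ be a finite sequence of operators of positive degree on $\mathcal B=\mathrm{Ind}(\mathcal K)$. Then*
$$\Gamma\colon\mathcal K\to\mathcal B_{\mathbf a}$$
*is fully faithful, and its essential image consists of the Koszul-finite objects of $\mathcal B_{\mathbf a}$.*

*Proof.* The t-structure extends to a right complete t-structure on $\mathcal B$, compatible with filtered colimits [AGH, Proposition 2.13]. Its heart is $\mathrm{Ind}(\mathcal K^\heartsuit)$, in which $\mathcal K^\heartsuit$ is closed under subquotients by the noetherian hypothesis.

Call an object *acyclic* if it has no cohomology. An acyclic object $N$ lies in $\mathcal B^{\le m}$ for every $m$, so $\mathrm{Hom}(N,E)=0$ for $E\in\mathcal K$. By Lemma 2.1, the cone of $\Gamma F\to F$ is acyclic for every $F\in\mathcal B$. So for $E,E'\in\mathcal K$ we have
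$$\mathrm{Hom}(\Gamma E,\Gamma E')=\mathrm{Hom}(\Gamma E,E')=\mathrm{Hom}(E,E').$$
Thus $\Gamma$ is fully faithful on $\mathcal K$. Its image $\Gamma\mathcal K$ is a full stable subcategory containing the compact objects of $\mathcal B_{\mathbf a}$. Each $\Gamma E$ is Koszul-finite, because $(\Gamma E)/\mathbf a=\Gamma(E/\mathbf a)=E/\mathbf a$ is compact.

For the converse we induct on the length of $\mathbf b$. Let $b$ be an operator of positive degree on $\mathcal B_{\mathbf a}$ for which every object is torsion. Let $F\in \mathcal B_{\mathbf a}$ satisfy $F/b\in\Gamma\mathcal K$. We must show that $F\in\Gamma\mathcal K$.

The operator $b$ need not extend to $\mathcal B$. However, the proof of Lemma 2.1 still works if we use the map $\Gamma\tau^{\le i}F\to F$, whose source has the same cohomology as $\tau^{\le i}F$. So (2.1) holds for $b$. It follows that $F$ has finitely many non-zero cohomology objects, all lying in $\mathcal K^\heartsuit$.

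Hence $E=\tau^{\ge m}F$ lies in $\mathcal K$, and for $m\ll0$ the fiber $N$ of the induced map $F\to\Gamma E$ is acyclic. The object $N/b$ is acyclic too. It also lies in $\Gamma\mathcal K$, being the fiber of $F/b\to(\Gamma E)/b$. An object $\Gamma E'$ with $E'\in\mathcal K$ has the same cohomology as $E'$, so it is acyclic only if it is zero. Therefore $N/b=0$, so $N=0$ and $F\simeq\Gamma E$. ∎

**Remark 2.4.** Positivity can't be dropped: the torsion modules over $\mathbb C[z]$, with $z$ in degree $0$, only remember $\mathbb C[[z]]$. Testing finiteness by tensoring with a Koszul complex is familiar from local algebra; see in particular the description of dualizable torsion objects by Benson, Iyengar, Krause and Pevtsova [BIKP]. Neeman [Ne] recovers coherent complexes from perfect ones by a different method, using metrics on triangulated categories.

## 3 Coherent D-modules and Coherent Sheaves

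We'll now apply these ideas to the two sides of geometric Langlands. We write $\mathrm{Bun}=\mathrm{Bun}_{G^\vee}$ and $\mathrm{Flat}=\mathrm{Flat}_G$, and fix a point $x\in C$.

### 3.1 Renormalized D-modules

Let $Y=X/H$ be the quotient of a scheme of finite type by a linear algebraic group. Let $\mathrm D^{\rm coh}(Y)$ be the category of bounded coherent complexes of D-modules, and set $\mathrm D^{\rm ren}(Y)=\mathrm{Ind}(\mathrm D^{\rm coh}(Y))$.

The natural functor $\mathrm D^{\rm ren}(Y)\to\mathrm D(Y)$ is an equivalence on bounded below objects. This holds because every D-module is the union of its coherent submodules, and maps out of a coherent complex commute with filtered colimits that are uniformly bounded below. Unlike $\mathrm D^{\rm ren}(Y)$, the category $\mathrm D(Y)$ has no non-zero acyclic objects.

We'll need three formal properties.

**(a)** Suppose a functor $\mathrm D(Y)\to\mathrm D(Y')$ sends $\mathrm D^{\ge0}$ into some $\mathrm D^{\ge -d}$. By ind-extension from coherent objects it induces a functor on renormalized categories, which agrees with the original on bounded below objects. So composites, adjunctions, base change isomorphisms and exact triangles of such functors carry over. This applies to $f^!$, to $f^*$ for smooth $f$, and to $f_*$ for representable $f$. These functors commute with the operators given by cohomology classes on the target of $f$.

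**(b)** Suppose $H$ is connected. Then $H^\bullet(BH)=\mathbb C[c_1,\dots,c_r]$, with the $c_i$ in positive even degrees. The symmetric monoidal category $\mathrm D^{\rm coh}(BH)\simeq\mathrm{Perf}(H^\bullet(BH))$ acts on $\mathrm D(Y)$ and on $\mathrm D^{\rm ren}(Y)$. For a connected subgroup $M$, let $\pi\colon X/M\to X/H$ be the projection. Base change and the projection formula give
$$\pi_*\pi^*F\simeq F\otimes_{H^\bullet(BH)}C^\bullet(BM).\tag{3.1}$$
If $M$ is trivial, the right side is a shift of $F/\mathbf c$. If $M$ contains a maximal torus of $H$, then $H^\bullet(BM)$ is finite free over $H^\bullet(BH)$, and (3.1) is the Leray–Hirsch isomorphism.

**(c)** For a torus $S$ we have $\mathrm D^{\rm ren}(Y\times BS)\simeq \mathrm D^{\rm ren}(Y)\otimes H^\bullet(BS)\text{-mod}$. Indeed, pullback from $Y$ identifies the abelian categories of D-modules, so pulled back objects generate. Maps between them are computed by the Künneth formula.

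We'll also use two results of Drinfeld and Gaitsgory.

**(D1)** [DG1, §§8.1, 10.2] The category $\mathrm D(Y)$ is compactly generated, and its compact objects are coherent. If all automorphism groups in $Y$ are unipotent, then all coherent objects are compact.

**(D2)** [DG2, §4.1] The stack $\mathrm{Bun}$ is the union of an increasing sequence of quasi-compact opens $j\colon U\to\mathrm{Bun}$ which are *co-truncative*, meaning that $j^*$ has a left adjoint $j_!$. This adjoint is fully faithful. The category $\mathrm D(\mathrm{Bun})$ is compactly generated, and its compact objects are the $j_!F$ with $U$ as above and $F$ compact.

Every quasi-compact open $U\subset\mathrm{Bun}$ is a quotient $X/H$. Here $X$ is the scheme of bundles in $U$ trivialized over the divisor $Nx$ for $N\gg0$, and $H=G^\vee(\mathcal O_{Nx})$. The characteristic classes of the fiber at $x$ give an action of
$$A=H^\bullet(BG^\vee)=H^\bullet(BH)=\mathbb C[c_1,\dots,c_r].$$
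These are the local observables of the A-twisted theory.

**Definition 3.1.** The full subcategory $\mathrm D_!^{\rm coh}(\mathrm{Bun})\subset\mathrm D(\mathrm{Bun})$ consists of the objects $j_!F$ with $U$ quasi-compact and co-truncative and $F\in\mathrm D^{\rm coh}(U)$. We set
$$\mathrm D^{\rm ren}(\mathrm{Bun})=\lim_U\mathrm D^{\rm ren}(U),$$
where the limit is taken over quasi-compact opens, along the restriction functors.

### 3.2 Restriction to the Zero Vacuum in the A-Twist

We begin by showing that the classes $c_i$ account for the whole difference between coherence and compactness.

**Lemma 3.2.** *Let $U\subset\mathrm{Bun}$ be a quasi-compact open. An object $F\in\mathrm D(U)$ is coherent if and only if $F/\mathbf c$ is compact.*

*Proof.* If $F/\mathbf c$ is compact then it is coherent by (D1). Applying (2.1) repeatedly shows that $F$ is coherent.

Conversely, let $p\colon\widetilde U\to U$ be the $G^\vee$-torsor of trivializations of the fiber at $x$. In a faithful representation, the characteristic polynomial of an automorphism of a bundle is constant along $C$. So an automorphism that is trivial at $x$ is unipotent. By (D1), $p^*F$ is compact whenever $F$ is coherent.

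The Koszul complex $A/\mathbf c$ is self-dual up to a shift. So (3.1) gives, up to shifts,
$$\mathrm{Hom}(F/\mathbf c,F')\simeq\mathrm{Hom}(F,F'/\mathbf c)\simeq\mathrm{Hom}(F,p_*p^*F')\simeq\mathrm{Hom}(p^*F,p^*F').$$
The last expression commutes with colimits in $F'$. ∎

**Proposition 3.3.** *For $F\in\mathrm D(\mathrm{Bun})$ the following are equivalent:*

1. *$F\in\mathrm D_!^{\rm coh}(\mathrm{Bun})$;*
2. *$F/\mathbf c$ is compact;*
3. *$F$ is Koszul-finite.*

*Such an $F$ is coherent on every quasi-compact open.*

*Proof.* Let $F=j_!F_U$ with $F_U$ coherent. The object $F/\mathbf c$ lies in the image of $j_!$, which is a full stable subcategory. So it equals $j_!(F_U/\mathbf c)$, which is compact by Lemma 3.2. Thus (1) implies (2).

By Lemma 2.1 each $F[c_i^{-1}]$ is acyclic, and hence zero, for every $F\in\mathrm D(\mathrm{Bun})$. Thus (2) implies (3).

To see that (3) implies (1), we induct on the length of $\mathbf b$. Compact objects satisfy (1) by (D1) and (D2). So suppose that $b$ has positive degree, that every object is $b$-torsion, and that $F/b=j_!E$ with $E\in\mathrm D^{\rm coh}(U)$.

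Let $N$ be the cone of $j_!j^*F\to F$. Then $N$ vanishes on $U$, and so does $N/b$. But $N/b$ is the cone of $(j_!j^*F)/b\to F/b$, so it lies in the image of $j_!$. Therefore $N/b=0$, so $N=0$ and $F=j_!j^*F$. Restricting (2.1) to $U$ shows that $j^*F$ is bounded and coherent.

Finally, restriction to a quasi-compact open preserves compact objects, since its right adjoint is continuous. The last claim now follows from (2) and Lemma 3.2. ∎

**Proposition 3.4.** *We have $\mathrm D^{\rm ren}(\mathrm{Bun})\simeq\mathrm{Ind}(\mathrm D_!^{\rm coh}(\mathrm{Bun}))$. The restriction of this category to the vacuum $0$ is $\mathrm D(\mathrm{Bun})$. On compact objects, $\Gamma$ is the inclusion of $\mathrm D_!^{\rm coh}(\mathrm{Bun})$ in $\mathrm D(\mathrm{Bun})$.*

*Proof.* Let $U\subset U'$ be quasi-compact and co-truncative. Restriction from $U'$ to $U$ has left adjoint $j_{U'}^*j_{U!}$. This preserves coherence by Proposition 3.3, so the adjunction passes to the renormalized categories.

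The limit in Definition 3.1 is therefore the colimit along these left adjoints. This colimit is the ind-completion of $\bigcup_Uj_{U!}\mathrm D^{\rm coh}(U)=\mathrm D_!^{\rm coh}(\mathrm{Bun})$.

The torsion subcategory is generated by the objects $F/\mathbf c$ with $F\in\mathrm D_!^{\rm coh}(\mathrm{Bun})$. These lie in the subcategory $\mathrm D(\mathrm{Bun})^c$ of compact D-modules. Conversely each $c_i$ is nilpotent on each object of $\mathrm D(\mathrm{Bun})^c$, since every object of $\mathrm D(\mathrm{Bun})$ is torsion. So the torsion subcategory is $\mathrm{Ind}(\mathrm D(\mathrm{Bun})^c)=\mathrm D(\mathrm{Bun})$. Finally, $\Gamma F$ represents the functor $\mathrm{Hom}(-,F)$ on $\mathrm D(\mathrm{Bun})^c$, so it is the D-module $F$. ∎

### 3.3 Duality over All Vacua

On the spectral side, $\mathrm{IndCoh}(\mathrm{Flat})=\mathrm{Ind}(\mathrm{Coh}(\mathrm{Flat}))$ [DG1, Theorem 3.3.5]. Two monoidal categories act on it and preserve nilpotent singular support [AG, §§11–12]. One is $\mathrm{QC}(\mathrm{Flat})=\mathrm{Ind}(\mathrm{Perf}(\mathrm{Flat}))$. The other is the category of line operators at $x$,
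$$\mathcal L=\mathrm{IndCoh}(BG\times_{\mathfrak g/G}BG).$$

Derived Satake identifies $\mathcal L$ with the renormalized spherical Hecke category of $G^\vee$. Taking endomorphisms of the unit, it identifies $\mathcal O(\mathfrak h^*[2]/W)$ with $A$. We use this identification from now on.

Singular supports consist of pairs $(\sigma,\phi)$, where $\sigma$ is a flat bundle and $\phi$ is a flat section of its coadjoint bundle. By [AG, §§9.2, 12.7], in the form given in [EY, §§2.2, 3.4], we have the following.

**(S)** If $f\in A$ is homogeneous of positive degree, an object of $\mathrm{IndCoh}(\mathrm{Flat})$ is $f$-torsion if and only if $f(\phi)$ vanishes on its singular support. In particular $\mathrm{IndCoh}(\mathrm{Flat})_{\mathbf c}=\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat})$.

We fix a square root of the canonical bundle of $C$, which identifies half-twisted and untwisted D-modules [GLC1, §1.1.5].

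**Theorem 3.5** ([GLC1–5]). *There is an equivalence $\mathbb L\colon\mathrm D(\mathrm{Bun})\simeq\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat})$. It is linear over $\mathrm{QC}(\mathrm{Flat})$* [GLC1, §1] *and over $\mathcal L$* [GLC2, §18]. *It intertwines the suitably normalized Eisenstein series functor $\mathrm{Eis}_!$ with $\mathrm{Eis}^{\rm spec}$* [GLC3].

**Theorem 3.6.**

1. *The functor $\mathbb L_{\rm coarse}$ restricts to an equivalence $\mathrm D_!^{\rm coh}(\mathrm{Bun})\simeq\mathrm{Coh}(\mathrm{Flat})$.*
2. *There is a unique equivalence $\mathbb L^{\rm ren}\colon\mathrm D^{\rm ren}(\mathrm{Bun})\simeq\mathrm{IndCoh}(\mathrm{Flat})$ extending $\mathbb L$.*
3. *The compact objects of $\mathcal L$ and of $\mathrm{QC}(\mathrm{Flat})$, and the functors $\mathrm{Eis}_!$, preserve the categories $\mathrm D_!^{\rm coh}$. The resulting actions and functors on $\mathrm D^{\rm ren}$ correspond under $\mathbb L^{\rm ren}$ to the spectral ones.*

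*Proof.* Apply Theorem 2.3 to $\mathcal K=\mathrm{Coh}(\mathrm{Flat})$. By (S), the functor $\Gamma$ identifies $\mathrm{Coh}(\mathrm{Flat})$ with the Koszul-finite objects of $\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat})$. By Proposition 3.3, the Koszul-finite objects of $\mathrm D(\mathrm{Bun})$ form $\mathrm D_!^{\rm coh}(\mathrm{Bun})$. Equivalences preserve Koszul-finiteness, so we obtain
$$\Gamma^{-1}\circ\mathbb L\colon\mathrm D_!^{\rm coh}(\mathrm{Bun})\xrightarrow{\ \sim\ }\mathrm{Coh}(\mathrm{Flat}).$$
The map $\Gamma E\to E$ has acyclic cone, so it becomes an isomorphism in $\mathrm{QC}(\mathrm{Flat})$. Hence this equivalence is the restriction of $\mathbb L_{\rm coarse}$. This proves (1).

By Proposition 3.4 its ind-completion is an equivalence $\mathbb L^{\rm ren}$. It agrees with $\mathbb L$ on $\mathrm D(\mathrm{Bun})^c$, and therefore on $\mathrm D(\mathrm{Bun})$. If $\mathbb L'$ is any equivalence extending $\mathbb L$, passing to right adjoints gives $\Gamma\mathbb L'\simeq\mathbb L\Gamma$. Since $\mathbb L'$ preserves compact objects, and $\Gamma$ is fully faithful on them, this determines $\mathbb L'$. This proves (2).

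For (3), let $\mathcal M$ be the monoidal category of compact objects in either $\mathcal L$ or $\mathrm{QC}(\mathrm{Flat})$. Its objects are dualizable; for $\mathcal L$ this holds because they are generated under cones and retracts by finite-dimensional representations of $G$. So $\mathcal M$ preserves $\mathrm{Coh}(\mathrm{Flat})$, and $\Gamma$ is $\mathcal M$-linear, being right adjoint to an $\mathcal M$-linear functor.

Thus $\Gamma$ embeds $\mathrm{Coh}(\mathrm{Flat})$ as an $\mathcal M$-submodule of $\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat})$. By Theorem 3.5, $\mathrm D_!^{\rm coh}(\mathrm{Bun})$ is an $\mathcal M$-submodule of $\mathrm D(\mathrm{Bun})$, and the equivalence in (1) is $\mathcal M$-linear. Now pass to ind-completions.

It remains to treat Eisenstein series, for a parabolic subgroup with Levi quotient $L$. The normalization of $\mathrm{Eis}_!$ amounts to precomposition with an autoequivalence, and autoequivalences preserve $\mathrm D_!^{\rm coh}$ by Proposition 3.3. So we may check that $\mathrm D_!^{\rm coh}$ is preserved for the unnormalized functor.

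This functor is left adjoint to the constant term functor, which is continuous [DG3]. The constant term functor is $\mathrm{Perf}(A)$-linear by the projection formula, where $A$ acts on $\mathrm D(\mathrm{Bun}_{L^\vee})$ through $A_L=H^\bullet(BL^\vee)$. So $\mathrm{Eis}_!$ is $\mathrm{Perf}(A)$-linear and preserves compact objects.

Let $F\in\mathrm D_!^{\rm coh}(\mathrm{Bun}_{L^\vee})$. The $A_L$-module $A_L/\mathbf c$ is finite-dimensional, so it is a finite extension of shifts of the augmentation module. By Proposition 3.3 for $L^\vee$, the object $F/\mathbf c$ is compact. Hence $(\mathrm{Eis}_!F)/\mathbf c$ is compact, and $\mathrm{Eis}_!F\in\mathrm D_!^{\rm coh}(\mathrm{Bun})$.

The functor $\mathrm{Eis}^{\rm spec}$ is a quasi-smooth pullback followed by a proper schematic pushforward [AG, §13.2]. It preserves coherent complexes and has bounded amplitude, so it also preserves acyclic objects. With $E=\mathbb L^{\rm ren}F$, we get natural isomorphisms in $\mathrm{QC}(\mathrm{Flat})$,
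$$\mathbb L_{\rm coarse}(\mathrm{Eis}_!F)\simeq\mathrm{Eis}^{\rm spec}(\Gamma E)\simeq\mathrm{Eis}^{\rm spec}(E).$$
By (1), this is the required compatibility. ∎

In particular $\mathbb L^{\rm ren}$ is $A$-linear. After adjoining $t^{\pm1}$, it identifies the restrictions of the two sides to any vacuum $v\in\mathfrak h^*/W$.

**Remark 3.7.** The existence and uniqueness of the extension use nothing about $\mathbb L$ except that it is an equivalence. The compatibilities in Theorem 3.5 enter only in part (3).

## 4 Consequences

### 4.1 Singular Support from Equivariant Stalks

We'll now compute supports on the automorphic side. The answer is modelled on Quillen's description of the spectrum of equivariant cohomology [Qu]. Compare also the stalkwise criterion for compactness in [DG1, §10.2].

Let $\mathcal P$ be a $G^\vee$-bundle and let $S\subset\mathrm{Aut}(\mathcal P)$ be a torus. These define a map $i\colon BS\to\mathrm{Bun}$. The *equivariant stalk* of $F$ is
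$$M_{\mathcal P,S}(F)=H^\bullet(BS,i^!F).$$
It is a graded module over $H^\bullet(BS)$, and hence over $A$.

**Theorem 4.1.** *Let $F\in\mathrm D_!^{\rm coh}(\mathrm{Bun})$, and let $f\in A$ be homogeneous of positive degree. The following are equivalent:*

1. *$f(\phi)$ vanishes on the singular support of $\mathbb L^{\rm ren}F$;*
2. *$f$ acts nilpotently on $F$;*
3. *$M_{\mathcal P,S}(F)[f^{-1}]=0$ for all $(\mathcal P,S)$.*

*Proof.* Conditions (1) and (2) are equivalent by (S) and Theorem 3.6. Clearly (2) implies (3).

Assume (3), and write $F=j_!F_U$ with $U=X/H$. We must show that $F_U[f^{-1}]=0$ in $\mathrm D^{\rm ren}(U)$. Let $T\subset H$ be a maximal torus. By (3.1), we may check this after pulling back to $X/T$.

By the generic slice theorem [Th, Proposition 4.10], $X/T$ has a finite stratification with strata $Y\times BT'$. Here $Y$ is a smooth affine variety and $T'\subset T$ is a closed subgroup. By the excision triangles, it suffices to check the vanishing after $!$-restriction to each stratum. We may then pull back along the finite étale cover $g\colon Y\times BS\to Y\times BT'$, where $S$ is the identity component of $T'$, because the identity functor is a summand of $g_*g^!$.

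Let $F'$ be the resulting pullback of $F_U$. By (c), it is an $H^\bullet(BS)$-module in $\mathrm D(Y)$. Let $N$ be the complex of $\mathcal O(Y)$-modules underlying $F'[f^{-1}]$. We must show that $N=0$.

The derived fibers of $N$ at closed points compute shifts of the modules in (3), so they vanish. Moreover $N$ has cohomology of countable dimension over $\mathbb C$. Indeed, $F'$ is bounded with countably generated cohomology D-modules, and each of these contributes its tensor product with $H^\bullet(BS)[f^{-1}]$.

We show by induction on dimension that the derived restriction of $N$ to each closed integral subscheme $Y'\subset Y$ vanishes. We know this for points. If $\dim Y'>0$, the inductive hypothesis shows that every non-zero function on $Y'$ acts invertibly on $N|_{Y'}$. So the cohomology of $N|_{Y'}$ is a vector space over the field $\mathbb C(Y')$. That field has uncountable dimension over $\mathbb C$, so the cohomology is zero. Taking $Y'=Y$ finishes the proof. ∎

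**Example 4.2.** Let $U$ be a quasi-compact co-truncative open containing the trivial bundle, and let $F$ be the extension by zero of the constant sheaf on $U$. Its equivariant stalk at the trivial bundle, for a maximal torus, is a free $A$-module. So $\mathbb L^{\rm ren}F$ is a coherent complex whose singular support dominates $\mathfrak h^*/W$.

### 4.2 The Factorization Conjecture

Write $\mathrm{Bun}_n$ and $\mathrm{Flat}_n$ when the group is $\mathrm{GL}_n$. The moduli space of vacua is then $\mathrm{Sym}^n=\mathrm{Sym}^n(\mathbb A^1)$. Its $k$-th elementary symmetric function acts by the degree zero operator $t^{-k}c_k$, where $c_k$ is the $k$-th Chern class. For a connective commutative dg algebra $R$ we put
$$\mathcal D_R(Y)=\mathrm D^{\rm ren}(Y)\otimes R[t^{\pm1}]\text{-mod}.$$

We recall the notion of a factorization category on $\mathbb A^1$ [Ra], here taken over $\mathbb C[t^{\pm1}]$. An $R$-point of the de Rham Ran space is a finite non-empty subset $\underline v$ of the reduced ring $H^0(R)^{\rm red}$. Two such subsets $\underline v,\underline w$ are *disjoint* if all the differences $v_i-w_j$ are units. A factorization category assigns to each $(R,\underline v)$ an $R[t^{\pm1}]$-linear category $\mathfrak C_{\underline v}$, together with equivalences
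$$\mathfrak C_{\underline v}\otimes_{R[t^{\pm1}]}\mathfrak C_{\underline w}\simeq\mathfrak C_{\underline v\cup\underline w}\tag{4.1}$$
for disjoint pairs. These data must be compatible with base change in $R$, and coherently associative and commutative.

Let $Z^n_{\underline v}\subset\mathrm{Spec}\,H^0(R)\times\mathrm{Sym}^n$ be the locus of divisors whose support is exactly $\underline v$. View a divisor as a monic polynomial $d(z)$. Then this locus is defined by the conditions $d(v_i)=0$ and $d\mid\prod_i(z-v_i)^n$, so it is cut out by finitely many equations. Define
$$\mathfrak C_{\underline v}=\bigoplus_{n\ge1}\Big(\mathrm{IndCoh}(\mathrm{Flat}_n)\otimes R[t^{\pm1}]\text{-mod}\Big)_{Z^n_{\underline v}}\ \simeq\ \bigoplus_{n\ge1}\mathcal D_R(\mathrm{Bun}_n)_{Z^n_{\underline v}},$$
where the equivalence is Theorem 3.6. We'll work with the right side, where direct sum of vector bundles supplies a commutative product.

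**Theorem 4.3.** *Pushforward along direct sum makes $\mathfrak C$ a factorization category on $\mathbb A^1$. Its fiber at a set of $k$ distinct points of $\mathbb C$ is*
$$\bigoplus_{n_1,\dots,n_k\ge1}\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat}_{\mathrm{GL}_{n_1}\times\cdots\times \mathrm{GL}_{n_k}})[t^{\pm1}].$$

We'll first establish a Künneth formula.

**Lemma 4.4.** *The external product gives an equivalence*
$$\mathrm D^{\rm ren}(\mathrm{Bun}_a)\otimes\mathrm D^{\rm ren}(\mathrm{Bun}_b)\simeq\mathrm D^{\rm ren}(\mathrm{Bun}_a\times\mathrm{Bun}_b).$$

*Proof.* Call the left side $\mathcal B$. By Theorem 3.6 and the Künneth formula for ind-coherent sheaves [DG1, §4.2], we have $\mathcal B\simeq\mathrm{IndCoh}(\mathrm{Flat}_a\times\mathrm{Flat}_b)$. So Theorem 2.3 applies to $\mathcal B$ and the Chern classes of the two factors.

By Proposition 3.4, the torsion subcategory is $\mathrm D(\mathrm{Bun}_a)\otimes\mathrm D(\mathrm{Bun}_b)=\mathrm D(\mathrm{Bun}_a\times\mathrm{Bun}_b)$, and $\Gamma(F\otimes F')=F\boxtimes F'$ for compact $F,F'$. By Theorem 2.3 and Proposition 3.3, $\Gamma$ identifies the compact objects of $\mathcal B$ with $\mathrm D_!^{\rm coh}(\mathrm{Bun}_a\times\mathrm{Bun}_b)$. Now pass to ind-completions. ∎

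*Proof of Theorem 4.3.* *Step 1: the commutative product.* The direct sum maps $\oplus\colon\mathrm{Bun}_a\times\mathrm{Bun}_b\to\mathrm{Bun}_{a+b}$ are schematic and quasi-compact, as we'll see in Appendix A. So $\bigoplus_{n\ge0}\mathrm D(\mathrm{Bun}_n)$ is symmetric monoidal under $F*F'=\oplus_*(F\boxtimes F')$.

Applying (a) over each quasi-compact open, the same formula defines a continuous bifunctor on $\mathcal D=\bigoplus_{n\ge0}\mathrm D^{\rm ren}(\mathrm{Bun}_n)$. The objects that are bounded below on every quasi-compact open form the same category before and after renormalization. They are closed under $*$, and the two products agree on them.

To obtain the higher coherences on $\mathcal D$, let $\mathcal S$ be the smallest full stable subcategory of $\bigoplus_n\mathrm D(\mathrm{Bun}_n)$ that contains every $\mathrm D_!^{\rm coh}(\mathrm{Bun}_n)$ and is closed under $*$. It is an essentially small symmetric monoidal category. By the previous paragraph it is also a full subcategory of $\mathcal D$ containing the compact objects.

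The induced functor $\Phi\colon\mathrm{Ind}(\mathcal S)\to\mathcal D$ has a fully faithful left adjoint, so it is a Verdier quotient. We have $\Phi(F*F')\simeq\Phi F*\Phi F'$, since both sides are continuous and agree on $\mathcal S$. So the kernel of $\Phi$ is an ideal. By [Lu, Proposition 2.2.1.9], $\mathcal D$ inherits a symmetric monoidal structure with product $*$.

*Step 2: factorization.* Each $\mathfrak C_{\underline v}$ is a full subcategory of the symmetric monoidal category $\mathcal D\otimes R[t^{\pm1}]\text{-mod}$, and these subcategories are compatible with base change. By the Whitney sum formula, $*$ covers the map $\nu$ that adds divisors. So it sends $\mathfrak C_{\underline v}\otimes\mathfrak C_{\underline w}$ into $\mathfrak C_{\underline v\cup\underline w}$. This defines the functors (4.1), and they inherit all their coherences from $\mathcal D$.

We must show that they are equivalences for disjoint pairs. By base change it suffices to treat the universal case $R=\mathbb C[v_i,w_j,(v_i-w_j)^{-1}]$. A divisor with support $\underline v\cup\underline w$ is uniquely the sum of a divisor with support $\underline v$ and one with support $\underline w$. So $\nu$ is injective on $Z^{a,b}=Z^a_{\underline v}\times_RZ^b_{\underline w}$, and there is a decomposition into closed subsets
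$$Z^n_{\underline v\cup\underline w}=\bigsqcup_{a+b=n}\nu(Z^{a,b}).$$
By Lemma 4.4, the functor (4.1) is the direct sum of the functors
$$\oplus_*\colon\mathcal D_R(\mathrm{Bun}_a\times\mathrm{Bun}_b)_{Z^{a,b}}\to\mathcal D_R(\mathrm{Bun}_{a+b})_{\nu(Z^{a,b})}.$$
Each of these is an equivalence by Proposition A.1.

*Step 3: the fibers.* Consider the automorphism $(\ell,\mathcal E)\mapsto(\ell,\ell\otimes\mathcal E)$ of $B\mathbb G_m\times\mathrm{Bun}_n$ over $B\mathbb G_m$. Write $H^\bullet(B\mathbb G_m)=\mathbb C[u]$. By (c), the automorphism induces a $\mathbb C[u]$-linear autoequivalence of $\mathbb C[u]\text{-mod}\otimes\mathrm D^{\rm ren}(\mathrm{Bun}_n)$, which adds $u$ to every Chern root.

For $v\in\mathbb C$, change base along $u\mapsto vt$. We obtain an autoequivalence of $\mathcal D_{\mathbb C}(\mathrm{Bun}_n)$ covering translation by $v$ on $\mathrm{Sym}^n$. So the restriction to the divisor $n[v]$ is equivalent to the restriction to $n[0]$. By Proposition 3.4, the latter is $\mathrm D(\mathrm{Bun}_n)[t^{\pm1}]$.

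By Step 2, the fiber at $k$ distinct points is therefore the direct sum of the categories $\mathrm D(\mathrm{Bun}_{n_1}\times\dots\times\mathrm{Bun}_{n_k})[t^{\pm1}]$. Theorem 3.5 puts this in the stated form. ∎

**Corollary 4.5.** *There is a $\mathbb C[t^{\pm1}]$-linear factorization algebra on $\mathbb A^1$ whose fiber at $k$ distinct points is the direct sum of the complexes of Hochschild chains*
$$\mathrm{HC}_\bullet\big(\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat}_L)\big)[t^{\pm1}],\qquad L=\mathrm{GL}_{n_1}\times\dots\times\mathrm{GL}_{n_k},\quad n_i\ge1.$$

*Proof.* Each $\mathfrak C_{\underline v}$ is compactly generated, and so is dualizable over $R[t^{\pm1}]$. Its Hochschild chain complex is the trace of its identity functor. This construction is symmetric monoidal, and commutes with base change and direct sums. Apply it to Theorem 4.3. ∎

**Remark 4.6.** Elliott and Yoo display their conjecture for Hochschild cochains, as a simplified stand-in for the categorical statement. Taking cochains doesn't turn (4.1) into an isomorphism, because the Künneth map for cochains fails to be surjective already for $\mathrm{GL}_1\times\mathrm{GL}_1$.

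Indeed, a degree zero class acts on the constant sheaf of each component of $\mathrm{Bun}_1\times\mathrm{Bun}_1$ by a scalar, giving a $\mathbb Z\times\mathbb Z$ matrix. Classes in the image of the Künneth map give matrices of finite rank. The projector onto the diagonal components gives the identity matrix.

**Remark 4.7.** At the level of cohomology, direct sum and the action of $B\mathbb G_m$ also underlie the factorization systems of Kontsevich and Soibelman [KS] and the vertex algebras of Joyce [Jo]. The analogy with [KS] was part of the motivation in [EY].

## Appendix A Localization for Direct Sums

In this appendix we'll prove the result used in Step 2 above. It is a categorical version of the localization theorem in equivariant cohomology [Qu, AB].

Let $R$ be an ordinary finitely generated $\mathbb C$-algebra, and let $n=a+b$. Put
$$B=R\otimes\mathcal O(\mathrm{Sym}^n),\qquad B'=R\otimes\mathcal O(\mathrm{Sym}^a\times\mathrm{Sym}^b).$$
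Addition of divisors is a finite flat map $\nu\colon\mathrm{Spec}\,B'\to\mathrm{Spec}\,B$. It is étale where the two divisors are disjoint.

**Proposition A.1.** *Let $Z\subset\mathrm{Spec}\,B'$ be a closed subset on which the two divisors are disjoint and $\nu$ is injective. Then*
$$\oplus_*\colon\mathcal D_R(\mathrm{Bun}_a\times\mathrm{Bun}_b)_Z\to\mathcal D_R(\mathrm{Bun}_n)_{\nu(Z)}$$
*is an equivalence.*

We'll use the classical theorem in the following form.

**(L)** Let a connected linear algebraic group $M$ with maximal torus $T$ act on a smooth scheme $Y$ of finite type. If $f\in H^\bullet(BM)\subset\mathcal O(\mathfrak t)$ vanishes on the Lie algebra of every stabilizer $T_y$, then $f$ is nilpotent in $H^\bullet(Y/M)$. Consequently, every object of $\mathcal D_R(Y/M)$ is supported on the product of $\mathrm{Spec}\,R$ with the image of the finitely many subspaces $\mathrm{Lie}(T_y)$.

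For $M=T$ this is [AB, §3]. The general case follows because $H^\bullet(Y/M)$ injects into $H^\bullet(Y/T)$.

*Proof of Proposition A.1.* Give $Z$ and $\nu(Z)$ their reduced structures. The map $Z\to\nu(Z)$ is finite, unramified and bijective on closed points, so it is an isomorphism. Since $\nu$ is étale along $Z$, we have $\nu^{-1}\nu(Z)=Z\sqcup Z'$ with $Z'$ closed, and $\nu$ identifies the formal neighborhoods of $Z$ and $\nu(Z)$. So for every $B$-module $P$ supported on $\nu(Z)$, the natural map
$$P\to\Gamma_Z(B'\otimes_BP)\tag{A.1}$$
to the summand supported on $Z$ is bijective.

*Step 1: factoring the direct sum map.* Fix a quasi-compact open $U\subset\mathrm{Bun}_n$. Write $U=X/H$ with $H=\mathrm{GL}_n(\mathcal O_{Nx})$. We choose $N$ large enough that $H^0(C,\mathcal End(\mathcal E)(-Nx))=0$ for every $\mathcal E\in U$.

Let $e$ be the projector onto the first $a$ coordinates. Let $M=\mathrm{GL}_a(\mathcal O_{Nx})\times\mathrm{GL}_b(\mathcal O_{Nx})$ be its centralizer in $H$, and let $T\subset M$ be the torus of constant diagonal matrices.

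The endomorphism $e$ of $\mathcal E|_{Nx}$ has at most one extension to $\mathcal E$, so any extension is idempotent. The obstruction to extending it is a section of the vector bundle on $X$ with fibers $H^1(C,\mathcal End(\mathcal E)(-Nx))$. Let $X'$ be the zero scheme of this section. Then $X'/M$ is the preimage of $U$ in $\mathrm{Bun}_a\times\mathrm{Bun}_b$, and over $U$ the direct sum map factors as
$$X'/M\xrightarrow{\ \iota\ }X/M\xrightarrow{\ \pi\ }X/H,$$
with $\iota$ a closed embedding. In particular the map is schematic and quasi-compact.

Tensoring with the dualizable category $R[t^{\pm1}]\text{-mod}$ commutes with limits, and supports can be checked on each $U$. So it is enough to show that $\iota_*$ and $\pi_*$ are equivalences on the restricted categories, and then take the limit over $U$.

*Step 2: the closed embedding.* Suppose $\xi\in\mathrm{Lie}(T_y)$ for a point $y\in X$ with underlying bundle $\mathcal E$. Then $\xi$ extends to an endomorphism of $\mathcal E$. If the two blocks of $\xi$ have disjoint spectra, then $e$ is a polynomial in $\xi$, so $e$ extends too and $y\in X'$.

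By (L), the category $\mathcal D_R((X\setminus X')/M)_Z$ is therefore zero. The excision triangle shows that $\iota_*$ and $\iota^!$ are inverse equivalences on objects supported on $Z$.

*Step 3: $\pi_*$ has a fully faithful left adjoint.* Let $F\in\mathcal D_R(X/H)$ be supported on $\nu(Z)$. Then $\pi^*F$ splits into summands supported on $Z$ and on $Z'$. The first summand $\Gamma_Z\pi^*F$ defines a left adjoint to
$$\pi_*\colon\mathcal D_R(X/M)_Z\to\mathcal D_R(X/H)_{\nu(Z)}.$$
Let $Q$ be a compact object of $\mathcal D_R(X/H)$. Then $\pi^*Q$ is compact, and (3.1) gives
$$\mathrm{Ext}^\bullet(\pi^*Q,\pi^*F)=B'\otimes_B\mathrm{Ext}^\bullet(Q,F).$$
So applying $\mathrm{Ext}^\bullet(Q,-)$ to the unit $F\to\pi_*\Gamma_Z\pi^*F$ gives the bijection (A.1). Hence the unit is an isomorphism.

*Step 4: $\pi_*$ is conservative on objects supported on $Z$.* The fiber product of $\pi$ with itself is $(X\times H)/(M\times M)$. The diagonal is closed in it, with open complement
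$$O=(X\times(H\setminus M))/(M\times M).$$
Let $q_1,q_2\colon O\to X/M$ be the projections. Base change and excision give an exact triangle
$$F\to\pi^!\pi_*F\to q_{2*}q_1^!F.\tag{A.2}$$

Suppose $(\xi_1,\xi_2)\in\mathfrak t\oplus\mathfrak t$ lies in the Lie algebra of the stabilizer of $(y,h)\in X\times H$. Then $\xi_1h=h\xi_2$, so $\xi_1$ and $\xi_2$ have the same image in $\mathrm{Sym}^n$. Suppose they also have the same image in $\mathrm{Sym}^a\times\mathrm{Sym}^b$, and that this image is a disjoint pair. Then a single polynomial takes both $\xi_1$ and $\xi_2$ to $e$. So $eh=he$, that is, $h\in M$.

By (L), every object of $\mathcal D_R(O)$ is therefore supported on a closed set of pairs $(z_1,z_2)$ with $\nu(z_1)=\nu(z_2)$, and this set contains no pair $(z,z)$ with $z\in Z$. Since $\nu$ is injective on $Z$, any such pair with $z_1\in Z$ has $z_2\in Z'$.

It follows that if $F$ is supported on $Z$, then $q_{2*}q_1^!F$ is supported on $Z'$. If in addition $\pi_*F=0$, then (A.2) shows that $F$ is supported on both $Z$ and $Z'$, so $F=0$.

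A conservative functor with a fully faithful left adjoint is an equivalence. ∎
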